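# Localization, finiteness and integrality for braided fusion categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galindo, Hong and Rowell proved that a simple object $X$ with a generalized or quasi-localization satisfies $\operatorname{FPdim}(X)^2\in\mathbb Z$, provided that braids span every $\operatorname{End}(X^{\otimes n})$. We remove this hypothesis for all braided fusion categories and treat non-simple objects as well. We also prove that finite braid images force weak integrality, with no pivotal or non-degeneracy assumption. Finally, we prove that the braid representations of every braided fusion category are defined over the algebraic integers.

## 1. Introduction

Let $X\ne0$ be an object of a braided fusion category $\mathcal C$ over $\mathbb C$. Write $X^n=X^{\otimes n}$ and $d(Y)=\operatorname{FPdim}Y$. Let $A_n\subset\operatorname{End}(X^n)$ be the image of the braid group algebra $\mathbb CB_n$, and let $\langle X\rangle$ be the fusion subcategory generated by $X$. A fusion category is *weakly integral* if its Frobenius–Perron dimension is an integer, or equivalently if $d(i)^2\in\mathbb Z$ for every simple $i$.

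A *localization* of $X$ is a Yang–Baxter operator on a finite-dimensional vector space whose representation of $\mathbb CB_n$ factors through a faithful representation of $A_n$, for every $n$. In a *generalized localization*, the operator acts on $k$ consecutive tensor factors and is shifted by $m$ factors from one generator to the next. In a *quasi-localization*, a nontrivial associator is allowed [GHR, §§3–4].

For simple $X$, Conjecture 6.1 of [GHR] predicts that the following are equivalent:

- **(a)** $X$ has a generalized localization.
- **(b)** $X$ has a quasi-localization.
- **(c)** $d(X)^2\in\mathbb Z$.
- **(d)** $B_n$ has finite image in $\operatorname{Aut}(X^n)$ for all $n$.

The formulation in [GHR] allows any Yang–Baxter operator on $X$. Some restriction is necessary, as the identity operator on the square of the Fibonacci object shows. We always use the braiding.

### Previous results

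- Theorem 6.3 of [GHR], extending [RW, Theorem 4.5], proves (a)⇒(c) and (b)⇒(c) **assuming that $A_n=\operatorname{End}(X^n)$ for all $n$**.
- Galindo [Ga2] proved that (c) implies the existence of a localization, hence (a) and (b). The November 2026 text cited here records the converse as open. The preprint is also listed under the title *A proof of the localization conjecture for braided fusion categories*; I have not seen a version that treats the converse.
- Finite braid images are known to imply weak integrality for non-degenerate pivotal categories [PF]. Li and Ruan [LR] prove this for pivotal categories whose dimensions are positive on the intersection of the Müger center and the adjoint subcategory. They reduce the general case to the open problem of the existence of pivotal structures.
- Condition (d) holds for weakly group-theoretical categories [GN].
- Godfard [Go1, Go2] proved that the braid representations of any braided fusion category are semisimple and defined over CM fields. Integrality is known in families of examples, such as the quantum group categories in [MW].

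### New results

**Theorem A.** *Let $X$ be any nonzero object of any braided fusion category. If $X$ has a localization, a generalized localization or a quasi-localization, then $\langle X\rangle$ is weakly integral.*

**Theorem B.** *Let $X$ be any nonzero object of any braided fusion category. If $B_n$ has finite image in $\operatorname{Aut}(X^n)$ for all $n$, then $\langle X\rangle$ is weakly integral.*

**Theorem C.** *In any braided fusion category, the representation of $B_n$ on $\operatorname{Hom}(\mu,X^n)$ has a basis in which all matrix entries are algebraic integers.*

**Corollary D.** *For simple $X$, conditions (a), (b), (c) and the existence of a localization are equivalent, and (d) implies all of them. Condition (d) holds if and only if all Galois conjugates of the braid representations of $X$ are unitarizable. In particular, (d) holds if every Galois conjugate of $\langle X\rangle$ is unitarizable as a fusion category.*

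I do not prove (c)⇒(d). By Corollary D, it would follow from a positive answer to the question in [GHR, §5] of whether every weakly integral fusion category is unitary.

### Results used

Besides standard facts on fusion categories [ENO1, DGNO], we use the following. One further input, on harmonic maps, is stated in §6.

**Semisimplicity** [Go1, Theorem 1.1]. The pure braid group acts semisimply on every space $\operatorname{Hom}(\mu,Y_1\otimes\cdots\otimes Y_n)$. Consequently each $A_n$ is semisimple.

**Ocneanu rigidity** [ENO1, §2.7; GHS, §3]. A fusion category has finitely many tensor autoequivalences up to isomorphism. Its Davydov–Yetter cohomology, with coefficients in any object of its Drinfeld center, vanishes in positive degrees. A braided fusion category is defined over a number field.

## 2. Preliminaries

We take $\mathcal C$ strict and put $d=d(X)$. Let $\Delta$ be the largest dimension of a simple object, and set
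$$H(Y)=\bigoplus_{\mu\text{ simple}}\operatorname{Hom}(\mu,Y).$$
This is a faithful $\operatorname{End}(Y)$-module, and $d(Y)/\Delta\le\dim H(Y)\le d(Y)$. Every simple object of $\langle X\rangle$ occurs in some $X^n$ with $n\ge1$.

Theorem A uses only the following consequence of localizability.

**Lemma 2.1.** *If $X$ has a localization of any of the three kinds, there are traces $w:A_n\to\mathbb C$ such that $w(a\otimes b)=w(a)w(b)$ and $w(e)\in\mathbb Q_{>0}$ for every nonzero idempotent $e$.*

*Proof.* For a localization or quasi-localization, take the matrix trace. The operator representing a juxtaposition of two braids is conjugate, by an associator, to the tensor product of their operators. This gives multiplicativity.

For a generalized localization, take the normalized matrix trace, which defines a class function on $B_\infty$. The juxtaposition of $b$ and $b'$ is conjugate to the braid in which they are separated by many idle strands. They then act on disjoint tensor factors, so the trace is multiplicative.

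In all cases, faithfulness gives positivity on nonzero idempotents. ∎

An object is *transparent* if its double braiding with every object is trivial. To prove Theorems A and B, first replace $\mathcal C$ by $\langle X\rangle$. Then de-equivariantize by the maximal Tannakian subcategory of transparent objects [DGNO, §4]. The resulting braided functor is faithful and dominant. It leaves $A_n$ unchanged and divides $\operatorname{FPdim}\mathcal C$ by an integer. We may therefore make the following assumption in §§3–5.

> $\mathcal C=\langle X\rangle$, and the transparent objects form $\mathrm{Vec}$ or $\mathrm{sVec}$.

We regard transparent objects as super vector spaces. Let $P(Y)$ be the largest transparent summand of $Y$, and $P_Y$ the natural projection onto it. If $\psi$ is the odd line, then $\psi\otimes i\not\cong i$ for simple $i$ [ENO2, Proposition 2.6]. Thus
$$P(i\otimes i^*)\cong\mathbf 1. \tag{1}$$

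## 3. Recovering the transparent projection from braids

We show that the projections $P_{X^n}$ become linear combinations of braids after tensoring with one fixed nonzero idempotent. This is analogous to trace absorption, due to Razmyslov and Zubrilin, in the theory of polynomial identities.

**Lemma 3.1.** *Let $Y\neq0$ and $0<d'<d(Y)$. For arbitrarily large $n$, the $B_n$-module $H(Y^n)$ has an irreducible summand of dimension greater than $(d')^n$.*

*Proof.* Fix $m$ and decompose $Y^m=Y_1\oplus\cdots\oplus Y_s$ into simple objects. Then
$$H(Y^{mk})=\bigoplus_{\alpha\in\{1,\dots,s\}^k}H(Y_{\alpha_1}\otimes\cdots\otimes Y_{\alpha_k}).$$
Each summand has dimension at most $\Delta^k$. The copy of $B_k$ in $B_{mk}$ obtained by cabling permutes the summands through $S_k$.

An endomorphism commuting with $B_k$ is determined by one block for each $S_k$-orbit of pairs $(\alpha,\beta)$. There are at most $(k+1)^{s^2}$ such orbits. Hence the commutant of $B_{mk}$ has dimension at most $(k+1)^{s^2}\Delta^{2k}$.

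By semisimplicity this also bounds the length of the module. Some irreducible summand therefore has dimension at least
$$d(Y)^{mk}\,\Delta^{-2k-1}(k+1)^{-s^2}.$$
Choose $m$ with $d(Y)\Delta^{-2/m}>d'$ and let $k\to\infty$. ∎

Let $F_r$ be the free group of pure braids in which a first strand travels around $r$ fixed strands. It acts on $Y\otimes X^r$, naturally in $Y$. Its $a$-th generator $x_a$ moves $Y$ across $a-1$ copies of $X$, applies the double braiding with the next copy, and moves $Y$ back.

The group $F_r$ is normal in the pure braid group, so it acts semisimply. Consequently one element of $\mathbb CF_r$ acts, for all $Y$, as the equivariant projection $\pi_Y$ onto the invariant subobject $I_r(Y)\subset Y\otimes X^r$. The group $B_r$ on the last $r$ strands normalizes $F_r$, so it preserves $I_r(Y)$.

**Proposition 3.2.** *There are $r$ and a nonzero central idempotent $z\in A_r$ such that, for every object $Y$:*

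1. $(\mathrm{id}_Y\otimes z)\pi_Y=P_Y\otimes z$.
2. *The morphisms $(P_{Y\otimes X^k}\otimes\mathrm{id})(\mathrm{id}_Y\otimes b)$, for $0\le k\le r$ and $b\in B_r$, are jointly injective on $Y\otimes zX^r$.*

*Proof.* Let $j$ be simple and not transparent. Since $X$ generates $\mathcal C$, the endomorphism $h=c_{X,j}c_{j,X}-\mathrm{id}$ is nonzero. The corresponding morphism $j\to j\otimes X\otimes X^*$ is therefore injective.

Use the braiding to identify $I_r(j)$ with a subobject $U\subset X^r\otimes j$. Then $I_{r+1}(j)$ is the kernel of $g=(\mathrm{id}\otimes h)|_{U\otimes X}$. The preceding injection embeds $U$ in $\operatorname{im}(g)\otimes X^*$. Hence $d(\operatorname{im}g)\ge d(U)/d$, and
$$d(I_{r+1}(j))\le(d-d^{-1})\,d(I_r(j)).$$

Next, for any simple $i$, let $K_r(i)\subset i\otimes X^r$ be the common kernel of the morphisms in (2). It is stable under $B_r$. Consider the Markov chain on simple objects with transition probabilities
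$$p(j,l)=\frac{\dim\operatorname{Hom}(l,j\otimes X)\,d(l)}{d(j)\,d}.$$
Taking only $b=1$ shows that $d(K_r(i))/(d(i)d^r)$ is at most the probability that this chain, started at $i$, avoids transparent objects through time $r$. The chain is finite and irreducible, so this probability decays exponentially.

The finitely many $A_r$-modules $H(I_r(j))$ and $H(K_r(i))$ thus have dimension $O((d')^r)$ for some $d'<d$. By Lemma 3.1, for some $r$ there is a simple $A_r$-module too large to occur in any of them. Let $z$ be its central idempotent.

Then $z$ kills all the $I_r(j)$ and $K_r(i)$. Also $\pi_Y=\mathrm{id}$ for transparent $Y$. This proves both assertions for simple $Y$, and hence for all $Y$. ∎

## 4. Proof of Theorem B

Assume that the braid images of $X$ are finite, and fix a simple object $i$. Choose $p:i\otimes i^*\to\mathbf1$ and $q:\mathbf1\to i^*\otimes i$ with $p\circ\mathrm{coev}=1$ and $\mathrm{ev}\circ q=1$. Then
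$$(p\otimes\mathrm{id})(\mathrm{id}\otimes q)=|i|^{-2}\,\mathrm{id}_i,$$
where $|i|^2$ is Müger's squared norm. It satisfies $0<|i|^2\le d(i)^2$ [ENO1, Theorem 2.3 and Proposition 8.21]. We prove the reverse inequality by an estimate of Pimsner–Popa type.

Let $W=i^n\otimes(i^*)^n\otimes i^n$, and take $r,z$ from Proposition 3.2. Both $i$ and $i^*$ occur in powers of $X$. By cabling, the colour-preserving braids therefore act on $H(W\otimes X^r)$ through a finite group. Choose an invariant inner product.

Both $z$ and the equivariant projection onto the invariants of any subgroup are orthogonal projections. For a segment $Y$ of the word $W$, Proposition 3.2(1) expresses $P_Y\otimes z$ as a product of two such projections, after braiding $Y$ next to $X^r$. An idempotent of norm at most one is an orthogonal projection. Thus every such $P_Y$ is an orthogonal projection on the faithful $\operatorname{End}(W)$-module $H(W\otimes zX^r)$. All norms below are taken on this space.

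Let $E_1$ be the product of the commuting projections $P$ on the nested segments $i^k\otimes(i^*)^k$, $1\le k\le n$. Define $E_2$ similarly from the segments $(i^*)^k\otimes i^k$. By (1), $E_1$ consists of nested copies of $\mathrm{coev}$ and $p$, and $E_2$ of nested copies of $q$ and $\mathrm{ev}$. Therefore
$$E_2E_1E_2=|i|^{-2n}E_2. \tag{2}$$

The image of $\mathbb CB_n$ in $\operatorname{End}(i^n)$ is a quotient of a finite group algebra. Write its identity as a sum of $N_n$ orthogonal minimal self-adjoint projections $u$. Let $u_1$ and $u_3$ denote $u$ acting on the first and last blocks of $W$. We have
$$E_1u_1E_1=t(u)E_1,\qquad E_2u_3E_2=t'(u)E_2$$
for scalars $t(u),t'(u)\ge0$ with $\sum_ut(u)=\sum_ut'(u)=1$.

The zigzag identity gives $u_1E_2E_1=(E_2u_3)(u_1E_1)$. Since $u_1E_2$ is a nonzero orthogonal projection, (2) yields
$$|i|^{-n}=\|u_1E_2E_1\|\le\sqrt{t(u)t'(u)}.$$
Summing over $u$ and applying Cauchy–Schwarz gives $N_n\le|i|^n$. Lemma 3.1 now implies $d(i)\le|i|$. Thus $|i|^2=d(i)^2$.

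Every Galois conjugate of $\mathcal C$ satisfies the same hypotheses and has the same fusion rules. Hence $\sigma(|i|^2)=d(i)^2$ for all $\sigma\in\operatorname{Aut}(\mathbb C)$. The algebraic integer $d(i)^2$ is therefore rational, and so is an integer. ∎

## 5. Proof of Theorem A

We enlarge the braid algebras without losing the rational trace $w$. The enlarged algebras will contain the fixed points of a finite group acting on a full tower of endomorphism algebras. This replaces the hypothesis $A_n=\operatorname{End}(X^n)$.

### 5.1. Admissible morphisms

Let $\mathcal D$ be the additive, idempotent completion of the category with objects $X^n$, endomorphism algebras $A_n$, and no nonzero morphisms between different powers. It is semisimple and braided monoidal, and it maps faithfully to $\mathcal C$. A morphism of $\mathcal D$ that is injective in $\mathcal C$ has a left inverse in $\mathcal D$.

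Call a morphism $f$ of $\mathcal C$ between objects of $\mathcal D$ *admissible* if $f\otimes\mathrm{id}_T$ belongs to $\mathcal D$ for some nonzero $T\in\mathcal D$. Call $T$ a *witness*. Any nonzero summand in $\mathcal D$ of $T\otimes T'$ or $T'\otimes T$ is again a witness. Admissible morphisms are consequently closed under sums, composition and tensor product.

By Proposition 3.2(1), every $P_U$ is admissible, with witness $Q=zX^r$.

Witnesses can be chosen transparent. Given a witness $T$, choose $l$ so that $T_1=T\otimes Q\otimes X^l$ has $P(T_1)\ne0$. Both $P_{T_1}\otimes\mathrm{id}_{T_1}$ and its conjugate $\mathrm{id}_{T_1}\otimes P_{T_1}$ belong to $\mathcal D$. The image of their product is a transparent witness.

Let $\widehat{\mathcal D}$ be the category of images of admissible idempotents, with admissible morphisms. For such an idempotent $e$, set
$$w(e)=\frac{w(e\otimes\mathrm{id}_T)}{w(\mathrm{id}_T)}.$$
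This does not depend on the witness $T$. It is additive, multiplicative and invariant under equivalence of idempotents. It lies in $\mathbb Q_{>0}$ when $e\neq0$.

### 5.2. The symmetry group

Let $\mathcal D_0$ and $\widehat{\mathcal D}_0$ be the subcategories of transparent objects, and let $\omega:\mathcal D_0\to\mathrm{sVec}$ be the underlying-space functor. The space of matrix coefficients
$$\mathcal O=\bigoplus_{S\text{ simple in }\mathcal D_0}\omega(S)^*\otimes\omega(S)$$
is a supercommutative bialgebra representing the tensor endomorphisms of $\omega$. Let $\mathbf g$ be the universal tensor endomorphism. By semisimplicity, an even linear map between objects of $\mathcal D_0$ belongs to $\mathcal D_0$ exactly when it commutes with $\mathbf g$.

Let $G$ be the affine supergroup of tensor automorphisms of $\omega$. Its coordinate ring is obtained from $\mathcal O$ by inverting the elements $\delta_S$, where $\delta_S$ is the product of the determinants of the two even blocks of $\mathbf g_S$.

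The action of $G$ extends uniquely to $\widehat{\mathcal D}_0$. Indeed, suppose $S\otimes T\in\mathcal D_0$ with $0\ne T\in\mathcal D_0$, and put $h=g_{S\otimes T}(\mathrm{id}\otimes g_T)^{-1}$. On $S\otimes T\otimes T$, the operator $h\otimes\mathrm{id}$ commutes with the exchange of the two copies of $T$. Hence $h=g_S\otimes\mathrm{id}$ for a unique $g_S$. Passing to common witnesses shows that $g_S$ is independent of $T$, natural, and compatible with tensor products.

**Lemma 5.1.** *Every $G$-equivariant even endomorphism $f$ of an object $S\in\widehat{\mathcal D}_0$ is admissible.*

*Proof.* After tensoring with a transparent witness, assume $S\in\mathcal D_0$. The entries of $[\mathbf g_S,f]$ vanish in the coordinate ring of $G$. They are therefore killed by $\delta_{S'}^k$ for some nonzero $S'\in\mathcal D_0$ and some $k$.

Let $S'$ have dimension $(p|q)$, and let $\lambda=((q+1)^p,q)$. The Schur functor $\mathbb S_\lambda(\mathbb C^{a|b})$ is nonzero exactly when $\lambda_{a+1}\le b$ [BR]. Thus $T=\mathbb S_\lambda(S')\in\mathcal D_0$ is nonzero, while $\mathbb S_\lambda$ kills every proper graded subspace of $S'$. It therefore kills every non-invertible even endomorphism of $S'$.

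The entries of $\mathbf g_T$ are polynomials in those of $\mathbf g_{S'}$. By the Nullstellensatz and the nilpotence of odd elements, they are nilpotent modulo $\delta_{S'}$. For large $N$, all entries of $\mathbf g_{T^N}$ thus lie in $\delta_{S'}^k\mathcal O$. It follows that
$$[\mathbf g_{S\otimes T^N},f\otimes\mathrm{id}]=[\mathbf g_S,f]\otimes\mathbf g_{T^N}=0.$$
So $T^N$ is a witness for $f$. ∎

In a representation of an algebraic supergroup over $\mathbb C$, invariance can be tested on the complex points and the odd part of the Lie superalgebra [Ma]. The same holds for $G$. It is a countable inverse limit of algebraic supergroups along surjections, so its complex points and Lie superalgebra surject onto those of each quotient.

It therefore suffices to test invariance on two kinds of points $g\in G(\Lambda)$, which we call *test points*:

- all points with $\Lambda=\mathbb C$;
- points reducing to the identity, with $\Lambda=\mathbb C[\varepsilon]$ and $\varepsilon$ odd.

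The second kind is needed only if $\psi\in\mathcal C$. We regard $\Lambda$ as the commutative algebra $\mathbf1$ or $\mathbf1\oplus\psi$ in $\mathcal C$. A *$\Lambda$-morphism* $U\to U'$ is a morphism $U\to\Lambda\otimes U'$.

**Lemma 5.2.** *Let $g$ be a test point and $f:U\to U'$ a $\Lambda$-morphism between objects of $\widehat{\mathcal D}$. There is a unique $\Lambda$-morphism $g(f)$ such that*
$$P(g(f)\otimes\mathrm{id}_Y)=g\circ P(f\otimes\mathrm{id}_Y)\circ g^{-1}\qquad(Y\in\widehat{\mathcal D}).$$
*The assignment $f\mapsto g(f)$ preserves composition and tensor products and fixes admissible morphisms. Conversely, an element of $\operatorname{End}(X^n)$ fixed by all test points is admissible.*

*Proof.* Denote the right side by $\varphi_Y$. It is natural for admissible morphisms of $Y$. It also satisfies $\varphi_{Y\otimes S}=\varphi_Y\otimes\mathrm{id}_S$ for $S\in\widehat{\mathcal D}_0$. Hence it is natural for $\mathrm{id}_Y\otimes v$, where $v$ is any even linear map between objects of $\widehat{\mathcal D}_0$.

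Let $h:Y\to Y'$ be any morphism of $\mathcal C$. Choose $Z\in\mathcal D$ containing the dual of $Y$ as a summand in $\mathcal C$. The zigzag identity factors $h$ as
$$Y\longrightarrow Y\otimes P(Z\otimes Y')\longrightarrow P(Y\otimes Z)\otimes Y'\cong Y'\otimes P(Y\otimes Z)\longrightarrow Y'.$$
The first and last arrows tensor the identity with a vector and a covector. The middle arrows are admissible. Thus $\varphi$ is natural for all morphisms of $\mathcal C$, and it extends to all $Y\in\mathcal C$ by taking summands.

By Yoneda's lemma, its restriction to the even parts $\operatorname{Hom}(\mathbf1,U\otimes Y)$ is induced by a unique morphism $U\to\Lambda\otimes U'$. Replacing $Y$ by $Y\otimes\psi$ gives the same formula on odd parts.

Uniqueness shows that $g$ preserves composition, fixes admissible morphisms and commutes with $-\otimes\mathrm{id}_Y$. Since it fixes the braiding, it preserves all tensor products.

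Finally, suppose $f\in\operatorname{End}(U)$, with $U=X^n$, is fixed by all test points. Every $P(f\otimes\mathrm{id}_{X^k})$ is admissible by Lemma 5.1. Proposition 3.2(2) gives an admissible injection into a finite direct sum,
$$t:U\otimes Q\longrightarrow\bigoplus_{(k,b)}P(U\otimes X^k)\otimes X^{r-k},$$
and
$$t\circ(f\otimes\mathrm{id}_Q)=\Big(\bigoplus P(f\otimes\mathrm{id}_{X^k})\otimes\mathrm{id}\Big)\circ t.$$
After tensoring with a common witness, the right side belongs to $\mathcal D$ and $t$ has a left inverse in $\mathcal D$. Hence $f$ is admissible. ∎

**Lemma 5.3.**

1. *There is a normal subgroup $G_1\subset G(\mathbb C)$ of finite index such that each $g\in G_1$ acts on every $\operatorname{End}(X^n)$ by conjugation by $x^{\otimes n}$, for some $x\in\operatorname{Aut}(X)$.*
2. *Each odd test point acts by $f\mapsto f+[y_n,f]$. Here $y_n:X^n\to\psi\otimes X^n$ is the sum, over the $n$ strands, of a single morphism $y:X\to\psi\otimes X$.*

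*Proof.* By Lemma 5.2, a complex point induces a tensor autoequivalence of $\mathcal C$. Let $G_1$ be the kernel of the homomorphism to the finite group of isomorphism classes of such autoequivalences. For $g\in G_1$, take $x$ to be the component at $X$ of a monoidal isomorphism from the identity functor to $g$.

An odd test point has the form $f\mapsto f+\xi(f)$, where $\xi$ is a $\psi$-valued derivation for composition and tensor product. Since $\mathcal C$ is semisimple, there are morphisms $y_U:U\to\psi\otimes U$ with
$$\xi(f)=y_{U'}f-(\mathrm{id}_\psi\otimes f)y_U\qquad(f:U\to U').$$
The expression $y_{U\otimes U'}-y_U\otimes\mathrm{id}-\mathrm{id}\otimes y_{U'}$, with $\psi$ braided to the left, is natural in both variables. It is a Davydov–Yetter 2-cocycle with coefficients in $\psi$, hence a coboundary. Subtracting a natural transformation from $y$ makes the expression zero without changing $\xi$. This proves (2). ∎

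### 5.3. A tower of bounded index

Write $X=\bigoplus_{j=1}^sV_j\otimes X_j$. Here the $V_j$ are nonzero and transparent, and the simple objects $X_j$ are pairwise non-isomorphic even after tensoring with $\psi$. For transparent $S$, every morphism $X\to S\otimes X$ preserves this decomposition and acts only on the $V_j$.

Let $U\subset X^s$ be the sum of the $s!$ terms in which every index $j$ occurs once. Moving the transparent factors to the left gives
$$U\cong V\otimes Y,\qquad V=V_1\otimes\cdots\otimes V_s,\qquad Y=\bigoplus_{\pi\in S_s}X_{\pi(1)}\otimes\cdots\otimes X_{\pi(s)}.$$
Set
$$\mathcal E_n=\mathrm{id}_{V^n}\otimes\operatorname{End}(Y^n)\subset\operatorname{End}(U^n)\subset\operatorname{End}(X^{sn}).$$
The operators in Lemma 5.3 commute with the projection onto $U^n$, and on $U^n$ they act only on $V^n$. So $G_1$ and the odd test points fix $\mathcal E_n$ pointwise.

The whole group $G(\mathbb C)$ preserves $\mathcal E_n$. To see this, note that the projections onto the $V_j\otimes X_j$ are the minimal idempotents among those commuting with all morphisms $y:X\to S\otimes X$, $S\in\widehat{\mathcal D}_0$. They are therefore permuted, and the projection onto $U$ is fixed. Now sum such a morphism $y$ over the $s$ strands of one copy of $U$ in $U^n$. The operators obtained in this way form a $G(\mathbb C)$-stable set. They generate the full endomorphism superalgebra of $V^n$, so their commutant in $\operatorname{End}(U^n)$ is $\mathcal E_n$.

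Let $\Gamma=G(\mathbb C)/G_1$ and $\mathcal R_n=\mathcal E_n^\Gamma$. By Lemma 5.2, every element of $\mathcal R_n$ is admissible. We regard $\mathcal R_n$ as a unital subalgebra of $\operatorname{End}(Y^n)$. These subalgebras are closed under tensor products.

The algebra $\mathcal R_n$ is the corner of the semisimple algebra $\mathcal E_n\rtimes\Gamma$ at the averaging idempotent, so it is semisimple. Inducing a simple $\mathcal E_n$-module to the crossed product gives a module of length at most $|\Gamma|$. Applying the averaging idempotent then gives its restriction to $\mathcal R_n$. Consequently $H(Y^n)$ has length at most
$$L=|\Gamma|\cdot\operatorname{rank}\mathcal C$$
over $\mathcal R_n$. In particular, $\mathcal R_n$ has at most $L$ classes of minimal idempotents, and each such idempotent $e$ satisfies
$$1\le d(eY^n)\le L\Delta. \tag{3}$$

### 5.4. Conclusion

For a nonzero idempotent $e\in\mathcal R_n$, put $\varrho(e)=w(e)/d(eY^n)$. This quantity is multiplicative under tensor products. On an orthogonal sum it is a weighted average of its values on the summands.

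We claim that $\varrho$ is constant on the nonzero idempotents of each $\mathcal R_n$. Suppose not. Taking tensor powers and then minimal summands gives minimal idempotents $e,e'$ in some $\mathcal R_N$ with
$$\varrho(e)/\varrho(e')>(L\Delta)^L.$$
For $0\le a\le L$, let $e_a=e^{\otimes a}\otimes(e')^{\otimes(L-a)}$. By (3), the largest value of $\varrho$ on a minimal summand of $e_a$ lies in
$$[\varrho(e_a),\,(L\Delta)^L\varrho(e_a)].$$
These $L+1$ intervals are disjoint. Hence $\mathcal R_{NL}$ has $L+1$ inequivalent minimal idempotents, a contradiction.

Choose $n\ge1$ with $P(Y^n)\ne0$. The projection $P_{Y^n}$ belongs to $\mathcal R_n$, because it is the restriction of the admissible projection $P_{X^{sn}}$. The claim gives
$$\frac{d(P(Y^n))}{d(Y)^n}=\frac{w(P_{Y^n})}{w(\mathrm{id}_{Y^n})}\in\mathbb Q.$$
The numerator on the left is a positive integer. Thus $d(Y)^n=\big(s!\prod_jd(X_j)\big)^n$ is rational.

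Frobenius–Perron dimensions are totally real algebraic integers, and $|\sigma d(Z)|\le d(Z)$ for every Galois automorphism $\sigma$ and object $Z$. Equality must therefore hold for each $X_j$. Every simple object $i$ occurs in a tensor product of the $X_j$ and possibly $\psi$. The triangle inequality then forces $|\sigma d(i)|=d(i)$. Hence $\sigma d(i)=\pm d(i)$ for all $\sigma$, and $d(i)^2\in\mathbb Z$. ∎

## 6. Proof of Theorem C

Now $\mathcal C$ is any braided fusion category. Define it over a number field $K$ and fix a non-archimedean completion $K_v$. We prove that all its pure braid representations are bounded over $K_v$.

We use the differential forms attached to harmonic maps into buildings, as in Katzarkov [Ka] and Eyssidieux [Ey]. The idea of treating all the representations together, through their behaviour at the boundary, is also central to [Go1, Go2].

### 6.1. Harmonic norms

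Let $V$ be a finite-dimensional $K_v$-vector space. Its ultrametric norms form the extended Bruhat–Tits building of $\mathrm{GL}(V)$. An apartment consists of the norms diagonal in a given basis, and any two cells lie in a common apartment.

Call a family $u$ of norms, parametrized by a complex manifold, *harmonic* if it is locally Lipschitz and, outside a closed set $\Sigma$ of Hausdorff codimension at least two, it locally has the form
$$\Big\|\sum_j c_je_j\Big\|_x=\max_j|c_j|\exp(a_j(x))$$
for a basis $(e_j)$ and pluriharmonic functions $a_j$. Harmonic families are closed under direct sums, duals, exterior powers and external tensor products.

**Existence theorem** (Gromov–Schoen [GS, §§6–7]; also [KS, §2]). *For a connected smooth complex projective variety $M$, every semisimple representation $\pi_1(M)\to\mathrm{GL}(V)$ has an equivariant harmonic family on the universal cover.*

In this form the theorem follows by treating irreducible summands separately. An irreducible representation fixes no point at infinity of the building of $\mathrm{PGL}(V)$, so the cited existence, regularity and pluriharmonicity theorems apply. The determinant direction is supplied by a harmonic one-form on $M$.

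The set $\Sigma$ has zero Hausdorff measure in codimension one. It therefore admits cutoff functions whose gradients tend to zero in $L^1$. Consequently bounded holomorphic functions extend across $\Sigma$. Likewise, equalities and inequalities between $\partial\bar\partial$ of a Lipschitz function and a bounded form extend across $\Sigma$ as statements about currents.

The multiset of values $a_j(x)$ modulo $\log|K_v^\times|$ depends only on the norm, and it varies in a Lipschitz way. Off $\Sigma$ we thus obtain a well-defined multiset of holomorphic one-forms $\partial a_j$, the *characteristic forms*. Their power sums
$$s_m(u)=\sum_j(\partial a_j)^m\qquad(m\ge1)$$
are locally bounded, so they extend to holomorphic symmetric differentials. If all characteristic forms vanish, then $u$ is constant and the representation is bounded.

The following functoriality is known from the theory cited above. We include a proof because we need it for maps whose image may lie in $\Sigma$.

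**Lemma 6.1.** *Let $\phi:N\to M$ be a morphism of connected smooth projective varieties. Let $u$ and $u'$ be equivariant harmonic families for a representation and its pullback. Then $\phi^*s_m(u)=s_m(u')$.*

*Proof.* In any harmonic family, the logarithm of the norm of a fixed nonzero vector is plurisubharmonic. Indeed, off $\Sigma$ it is locally a maximum of pluriharmonic functions.

Apply this to the identity of $\bigwedge^kV$, measured from $u'(y)$ to $u(x)$, and restrict to $x=\phi(y)$ on the universal covers. The resulting plurisubharmonic function descends to $N$, so it is constant. In a basis diagonalizing both norms, it is the sum of the $k$ largest differences $a_j-a'_j$. Hence the multiset of these differences is constant.

By Baire's theorem, there is a nonempty connected open set on which $u\circ\phi$ and $u'$ each stay in one closed cell. There they are diagonal in one basis, and each $a_j-a'_j$ is constant. Choose $y_0$ in this set at which the number of distinct $a_j$ modulo $\log|K_v^\times|$ is maximal. The coincidences among them persist near $y_0$.

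Near $\phi(y_0)$, group the values belonging to $u$ into clusters around the distinct values at $\phi(y_0)$, and lift each cluster to $\mathbb R$. For one cluster, let $b$ be its mean and put $q=\sum(a_j-b)^2$. Both functions are Lipschitz. Off $\Sigma$,
$$\partial\bar\partial b=0,\qquad\partial\bar\partial q=2\sum\partial(a_j-b)\wedge\bar\partial(a_j-b). \tag{4}$$

On a tangent vector, the values of the forms $\partial(a_j-b)$ are the roots of a monic polynomial whose coefficients extend holomorphically. Their multiset thus extends continuously across $\Sigma$, and so does the last form in (4). The identities (4) hold as currents. By mollification, they pull back under $\phi$.

Since $q\circ\phi=0$ near $y_0$, all these roots vanish on vectors in the image of $d\phi$. Every characteristic form in the cluster therefore pulls back to $\partial(b\circ\phi)$, which equals the corresponding $\partial a'_j$. This proves the assertion near $y_0$, and hence everywhere. ∎

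In particular, $s_m$ depends only on the representation, and it is additive under direct sums.

### 6.2. Polynomials from braid representations

Let $M_n$ be the space of distinct points $z_0,\dots,z_n\in\mathbb C$ modulo translation. In the coordinates $x_a=(z_a-z_0)^{-1}$, it is the complement in $\mathbb C^n$ of the hyperplanes $x_a=0$ and $x_a=x_b$. The vector field $\partial/\partial z_0$ becomes
$$\zeta=\sum_{a=1}^nx_a^2\frac{\partial}{\partial x_a},$$
which is tangent to all these hyperplanes.

For objects $Y_0,\dots,Y_n$ and simple $\mu$, the space $\operatorname{Hom}(\mu,Y_0\otimes\cdots\otimes Y_n)$ gives a semisimple $K_v$-local system $\mathcal V_\mu$ on $M_n$.

Full twists of groups of strands act with finite order. This is Vafa's theorem [Et], applied to the spherical double cover of $\mathcal C$ [ENO1]. The monodromy around a puncture of any algebraic curve mapping to $M_n$ is conjugate to a product of powers of commuting full twists. It therefore has finite order too.

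By Selberg's lemma, $M_n$ has a finite Galois cover $M'$ on which the monodromy group is torsion-free. The local system then extends to every smooth projective compactification of $M'$. Any two such choices are dominated by a third. By Lemma 6.1, the differentials $s_m$ are independent of the choices and descend to $M_n$. Define
$$F_m(Y_0;Y_1,\dots,Y_n)=\sum_\mu d(\mu)\,s_m(\mathcal V_\mu)(\zeta).$$
This is a holomorphic function on $M_n$, additive in each $Y_a$. We extend it multilinearly to $K_0(\mathcal C)\otimes\mathbb R$.

**Lemma 6.2.** *The function $F_m$ is a homogeneous polynomial of degree $m$ in $x_1,\dots,x_n$. It is invariant under permutations of the pairs $(Y_a,x_a)$, $a\ge1$, and satisfies*
$$F_m(Y_0;\dots,Y_{n-1},Y_n)\big|_{x_n=0}=d(Y_n)\,F_m(Y_0;\dots,Y_{n-1}), \tag{5}$$
$$F_m(Y_0;\dots,Y_{n-1},Y_n)\big|_{x_n=x_{n-1}}=F_m(Y_0;\dots,Y_{n-1}\otimes Y_n). \tag{6}$$

*Proof.* The braiding gives the symmetry. Scaling the coordinates is homotopic to the identity, so it preserves the local systems and their differentials. Hence $F_m(tx)=t^mF_m(x)$.

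Let $\Pi\cong M_{n-1}$ be one hyperplane with its intersections with the others removed. The normalization of $\mathbb C^n$ in $M'$ is smooth over $\Pi$, and locally it is a cyclic branched cover there. Choose the smooth compactification of $M'$ to contain this locus. Since $\zeta$ is tangent to $\Pi$, it lifts holomorphically. Thus $s_m(\mathcal V_\mu)(\zeta)$ extends across $\Pi$. By Hartogs' theorem $F_m$ is entire, and homogeneity makes it a polynomial.

A punctured tubular neighbourhood of $\Pi$ has fundamental group $\pi_1(M_{n-1})\times\mathbb Z$, and the second factor acts with finite order. After a finite cover, the boundary local system is therefore the restriction to the first factor. There are two cases.

- For $x_n=x_{n-1}$, this restriction doubles the last strand. It gives the representation with last label $Y_{n-1}\otimes Y_n$.
- For $x_n=0$, the last strand stays far from the others. The restriction is
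$$\bigoplus_\nu\operatorname{Hom}(\nu,Y_0\otimes\cdots\otimes Y_{n-1})\otimes\operatorname{Hom}(\mu,\nu\otimes Y_n),$$
with trivial action on the second factors.

Both representations are semisimple. Apply Lemma 6.1 to a smooth compactification of the finite cover of $\Pi$, chosen to map to the compactification of $M'$. The field $\zeta$ restricts to the corresponding field on $M_{n-1}$. This gives (6). It also gives (5), because
$$\sum_\mu d(\mu)\dim\operatorname{Hom}(\mu,\nu\otimes Y_n)=d(\nu)d(Y_n).\qquad∎$$

**Lemma 6.3.** *Every $F_m$ is zero.*

*Proof.* Fix $m\ge1$ and suppose otherwise. Among the monomials occurring for all choices of labels, choose one involving the largest number $n$ of distinct variables. Then $1\le n\le m$. By symmetry and (5), we may assume that it is $x^\alpha=x_1^{\alpha_1}\cdots x_n^{\alpha_n}$, with all $\alpha_a>0$, and that it occurs in $F_m(Y_0;Y_1,\dots,Y_n)$.

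Let $c(Y)$ be its coefficient when $Y_n$ is replaced by $Y$. Consider $F_m(Y_0;Y_1,\dots,Y_{n-1},Y,Z)$. By maximality, none of its monomials involves all $n+1$ variables. At most two of them therefore specialize to $x^\alpha$ when $x_{n+1}=x_n$. Equations (5) and (6) give
$$c(Y\otimes Z)=c(Y)d(Z)+d(Y)c(Z).$$

Take $Z$ to be the regular element $R=\sum_\mu d(\mu)\mu$. Since $Y\otimes R=d(Y)R$, we obtain $c(Y)d(R)=0$. Thus $c=0$, a contradiction. ∎

### 6.3. Conclusion

At a general point, let $\eta_{\mu,j}$ be the characteristic forms of $\mathcal V_\mu$. Lemma 6.3 says that
$$\sum_{\mu,j}d(\mu)\,\eta_{\mu,j}(\zeta)^m=0\qquad\text{for all }m\ge1.$$
The weights $d(\mu)$ are positive. Grouping equal values and using a Vandermonde determinant shows that every $\eta_{\mu,j}(\zeta)$ is zero.

The distinguished strand $z_0$ was arbitrary, and the fields $\partial/\partial z_a$ span the tangent space. All characteristic forms therefore vanish. The monodromy is bounded on a subgroup of finite index, and hence on the whole group.

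The representation of $B_n$ on $\operatorname{Hom}(\mu,X^n)$ is thus bounded at every finite place of $K$. Since $B_n$ is finitely generated, it preserves the standard lattice at almost every place. It therefore preserves a lattice over the ring of integers of $K$. This lattice becomes free over the ring of all algebraic integers, which proves Theorem C. ∎

*Proof of Corollary D.* A localization is both a generalized localization and a quasi-localization. The equivalences follow from Theorem A and Galindo's theorem that (c) implies the existence of a localization. Theorem B gives (d)⇒(c).

By Theorem C, each braid image is a discrete subgroup of a product of general linear groups over the archimedean completions of a number field. It is finite exactly when it is bounded in each factor, that is, when all Galois conjugates are unitarizable. Finally, every braiding on a unitary fusion category is unitary [Ga1, Theorem 3.2]. ∎

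## References

[BR] A. Berele, A. Regev, *Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras*, Adv. Math. 64 (1987).

[DGNO] V. Drinfeld, S. Gelaki, D. Nikshych, V. Ostrik, *On braided fusion categories I*, Selecta Math. 16 (2010).

[ENO1] P. Etingof, D. Nikshych, V. Ostrik, *On fusion categories*, Ann. of Math. 162 (2005).

[ENO2] P. Etingof, D. Nikshych, V. Ostrik, *Weakly group-theoretical and solvable fusion categories*, Adv. Math. 226 (2011).

[Et] P. Etingof, *On Vafa's theorem for tensor categories*, Math. Res. Lett. 9 (2002).

[Ey] P. Eyssidieux, *Sur la convexité holomorphe des revêtements linéaires réductifs d'une variété projective algébrique complexe*, Invent. Math. 156 (2004).

[Ga1] C. Galindo, *On braided and ribbon unitary fusion categories*, Canad. Math. Bull. 57 (2014).

[Ga2] C. Galindo, *Localization of weakly integral objects in braided fusion categories*, arXiv:2611.27972.

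[GHR] C. Galindo, S.-M. Hong, E. C. Rowell, *Generalized and quasi-localizations of braid group representations*, arXiv:1105.5048.

[GHS] A. M. Gainutdinov, J. Haferkamp, C. Schweigert, *Davydov–Yetter cohomology, comonads and Ocneanu rigidity*, Adv. Math. 414 (2023).

[GN] J. Green, D. Nikshych, *On the braid group representations coming from weakly group-theoretical fusion categories*, arXiv:1911.02633.

[Go1] P. Godfard, *Semisimplicity of conformal blocks*, arXiv:2507.06318.

[Go2] P. Godfard, *Hodge structures on conformal blocks*, arXiv:2406.07459.

[GS] M. Gromov, R. Schoen, *Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[Ka] L. Katzarkov, *On the Shafarevich maps*, Proc. Sympos. Pure Math. 62, Part 2 (1997).

[KS] N. Korevaar, R. Schoen, *Global existence theorems for harmonic maps to non-locally compact spaces*, Comm. Anal. Geom. 5 (1997).

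[LR] E. Li, Y. Ruan, *Property F and weak integrality of braided fusion categories*, arXiv:2611.06505.

[Ma] A. Masuoka, *Harish-Chandra pairs for algebraic affine supergroup schemes over an arbitrary field*, Transform. Groups 17 (2012).

[MW] G. Masbaum, H. Wenzl, *Integral modular categories and integrality of quantum invariants at roots of unity of prime order*, J. Reine Angew. Math. 505 (1998).

[PF] *Property F implies weak integrality for non-degenerate pivotal braided fusion categories*, arXiv:2611.12836.

[RW] E. C. Rowell, Z. Wang, *Localization of unitary braid group representations*, arXiv:1009.0241.
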